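\documentclass[a4paper,11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage[citecolor=blue,linkcolor=black,colorlinks]{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Rey}{\mathrm{Re}}
\newcommand{\di}{\mathop{}\!\mathrm{d}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[2]{\langle#1,#2\rangle}

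\begin{document}

\title[Kraichnan's logarithmic law as a lower bound]
{Kraichnan's logarithmic law as a lower bound in two-dimensional turbulence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the two-dimensional Navier--Stokes equations driven by a homogeneous force, white in time, that injects enstrophy at rate $\eta$. In 1971 Kraichnan predicted the spectrum $\eta^{2/3}k^{-3}(\log k)^{-1/3}$ for the direct cascade, which corresponds to a second order structure function of size $r^2(\eta\log(1/r))^{2/3}$. We prove the lower bound in this prediction at every scale of the direct range. The constant is absolute, and nothing is assumed on the solution except finite energy. The proof correlates the vorticity with a bounded passive scalar driven by the same noise, and bounds the flux of this correlation by a logarithmic commutator estimate. We also obtain lower bounds on the cumulative spectrum and on vorticity increments, and show that a cascade requires friction of order at most $(\log\Rey)^{-2/3}$. The matching upper bound remains open.
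\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction and main result}

Let $\TT^2_L=\R^2/(L\Z)^2$. We study the forced Navier--Stokes equations in vorticity form
\begin{equation}\label{NS}
\begin{dcases}
\di\omega+u\cdot\nabla\omega\di t=(\nu\Delta\omega-\alpha\omega+g)\di t+\di W
\quad\text{on }\TT_L^2\times(0,\infty),\\
u=\nabla^\perp\Delta^{-1}\omega,
\end{dcases}\tag{NS}
\end{equation}
with viscosity $\nu\ge0$ and linear friction $\alpha\ge0$. The mean free force $g$ is zero in all the results of this introduction except Theorem \ref{th:general}. Integrals in space are normalized, so that $\ip{f}{h}=L^{-2}\int fh\di x$. The norms $\norm{\cdot}_p$ and the Fourier coefficients $\hat f(k)$, $k\in(2\pi/L)\Z^2$, follow the same convention.

The noise is $W_t=\sum_n\sigma_n\beta^n_t$, where the $\beta^n$ are independent Brownian motions and the $\sigma_n$ are smooth and mean free. We assume that it is homogeneous:
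\begin{equation}\label{eq:noise}
\sum_n\sigma_n(x)\sigma_n(y)=2\sum_k q_k\,e^{ik\cdot(x-y)},
\end{equation}
with $q_k\ge0$ rapidly decreasing and not all zero. The injection rate, the forcing scale, the viscous scale and the Reynolds number are
\[
\eta:=\sum_kq_k,\qquad
\ell_f^{-2}:=\frac1\eta\sum_k|k|^2q_k,\qquad
\ell_\nu:=\nu^{1/2}\eta^{-1/6},\qquad
\Rey:=(\ell_f/\ell_\nu)^2 .
\]
By a \emph{solution} we mean an adapted, mean free, divergence free process $u$, with paths weakly continuous in $L^2$ and $\EE\norm{u_t}_2^2$ locally bounded in $t$, such that $\omega=\nabla^\perp\cdot u$ satisfies
\begin{equation}\label{eq:weak}
\di\ip{\omega}{\psi}
=\big(-\ip{u\otimes u}{\nabla\nabla^\perp\psi}+\ip{\omega}{\nu\Delta\psi-\alpha\psi}+\ip{g}{\psi}\big)\di t+\di\ip{W}{\psi}
\end{equation}
for every smooth $\psi$. For $\nu>0$ and $g=0$ it is classical \cite{KS} that statistically stationary solutions exist and obey the enstrophy balance
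\begin{equation}\label{eq:balance}
\alpha\,\EE\norm{\omega}_2^2+\nu\,\EE\norm{\nabla\omega}_2^2=\eta .
\end{equation}
The term \emph{stationary solution} always refers to these.

We are interested in the second order structure functions
\[
S(t,r):=\frac1{2\pi r}\int_{|h|=r}\EE\norm{u_t(\cdot+h)-u_t}_2^2,
\qquad
V(t,r):=\frac1{2\pi r}\int_{|h|=r}\EE\norm{\omega_t(\cdot+h)-\omega_t}_2^2 ,
\]
and we drop $t$ in the stationary case. Throughout the paper $c$, $C$ and the constants implicit in $\lesssim$ and $\simeq$ are positive and absolute, unless a dependence is indicated. The mean of $1-\cos(k\cdot h)$ on $\{|h|=r\}$ is comparable to $\min\{1,r^2|k|^2\}$, hence
\begin{equation}\label{eq:fourier}
\frac{S(t,r)}{r^2}\simeq\sum_k\min\{1,(r|k|)^{-2}\}\,\EE|\hat\omega_t(k)|^2,
\qquad
V(t,r)\simeq\sum_k\min\{1,r^2|k|^2\}\,\EE|\hat\omega_t(k)|^2 .
\end{equation}

\subsection*{The enstrophy cascade}
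According to Kraichnan \cite{Kr67} and Batchelor \cite{Ba}, when the box is large and $\nu$ and $\alpha$ are small, the injected enstrophy is carried to small scales with constant flux. Dimensional analysis then gives the energy spectrum $\eta^{2/3}k^{-3}$. For this spectrum, however, every octave contributes equally to the strain. Taking the accumulated strain into account, Kraichnan \cite{Kr71} corrected the prediction to
\[
E(k)\simeq\eta^{2/3}k^{-3}\big(\log(k\ell_f)\big)^{-1/3}.
\]
Falkovich and Lebedev \cite{FL} later recovered the same law by a Lagrangian argument. In view of \eqref{eq:fourier} it can be phrased as follows.

\begin{conjecture}[Kraichnan]\label{conj}
Keep $\eta$ and $\ell_f$ fixed, and let $L\to\infty$, $\nu\to0$ and $\alpha\to0$, in this order. Then, for every fixed $r\ll\ell_f$, stationary solutions satisfy in the limit
\begin{equation}\label{eq:K}
c\,r^2\big(\eta\log(\ell_f/r)\big)^{2/3}\le S(r)\le C\,r^2\big(\eta\log(\ell_f/r)\big)^{2/3}.
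\end{equation}
\end{conjecture}

The lower bound says that the spectrum is not steeper than Kraichnan's, and this point has long been debated. Saffman \cite{Sa} proposed $k^{-4}$ and Moffatt \cite{Mo} proposed $k^{-11/3}$. Polyakov's conformal theory \cite{Po} also gives exponents larger than $3$. Steeper spectra are often seen in simulations and experiments; we refer to \cite{BE} for a review.

\subsubsection*{Rigorous results}
The enstrophy flux is cubic in $\omega$, while the spectrum is quadratic. A flux estimate therefore bounds third moments from below, and passing to second moments costs an intermittency correction. In this way Sulem and Frisch \cite{SF} obtained the bound $11/3$ on the spectral exponent; see also Eyink \cite{Ey96} for stationary flows. Bedrossian, Coti Zelati, Punshon-Smith and Weber \cite{BCPW} proved the exact third order laws for stationary solutions, under a hypothesis of weak anomalous dissipation.

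A second group of results excludes anomalous enstrophy dissipation when the vorticity stays bounded in a suitable norm. See \cite{Ey01,TD} for decaying flows, and Constantin and Ramos \cite{CR} for steady forcing and fixed $\alpha>0$. These works indicate that the enstrophy must diverge in a cascade. To our knowledge, no lower bound with Kraichnan's logarithm has been proved for the second order statistics of \eqref{NS}.

\subsubsection*{Passive scalars}
More is known when the scalar does not act on the velocity. Crippa and De Lellis \cite{CDL} showed that a Sobolev field needs a time of order $\log(1/r)$ to mix to the scale $r$, and Eulerian forms of this estimate are given in \cite{Le,MS}. Bru\`e and Nguyen \cite{BN} turned logarithmic regularity, uniform in the diffusivity, into a logarithmic bound on the dissipation. Batchelor's cumulative spectrum was proved in \cite{BBPS} for a class of random flows, and Cooperman and Rowan \cite{CoR} derived lower bounds on the Fourier mass of a forced scalar from its flux. In these works the velocity is given and the scalar has moments of high order. For \eqref{NS} the size of the velocity gradient is the unknown, and we have only two moments at our disposal.

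\subsection*{The lower bound}
Our main result proves the first inequality in \eqref{eq:K}.

\begin{theorem}\label{th:main}
Let $L>0$ and $\nu,\alpha\ge0$, and let $u$ be any solution to \eqref{NS}. For every $T>0$ and every $r>0$ with $\max\{r,\ell_\nu\}\le\ell_f/100$,
\begin{equation}\label{eq:main}
\frac1T\int_0^TS(t,r)\di t\ \ge\ c\,r^2\min\left\{\eta T,\ \frac\eta\alpha,\
\left(\eta\log\frac{\ell_f}{\max\{r,\ell_\nu\}}\right)^{2/3}\right\}.
\end{equation}
In particular, every stationary solution satisfies
\[
S(r)\ge c\,r^2\big(\eta\log(\ell_f/r)\big)^{2/3}
\quad\text{if}\quad
\ell_\nu\le r\le\frac{\ell_f}{100}
\quad\text{and}\quad
\alpha\le\eta^{1/3}\big(\log(\ell_f/r)\big)^{-2/3}.
\]
\end{theorem}

We do not assume that a cascade takes place, nor any bound on higher moments. The theorem also covers weak solutions of the Euler equations, and the frictionless, non-stationary setting of \cite{Kr67,Kr71}. It is essential that $c$ does not depend on $L$. On a fixed torus with vanishing friction the energy may condense in the lowest modes, and $S$ is then large for an unrelated reason.

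The first two terms in the minimum are sharp. Indeed, for $\nu>0$ and $u_0=0$, It\^o's formula gives $S(t,r)\lesssim r^2\,\EE\norm{\omega_t}_2^2\le r^2\min\{2\eta t,\eta/\alpha\}$. We do not prove the upper bound in Conjecture \ref{conj}. That would require showing that the flow mixes its own vorticity efficiently, and our method gives no information on this (see also Remark \ref{rk:sharp}).

\subsubsection*{Idea of the proof of Theorem \ref{th:main}}
Let $A$ be the root mean square strain at scales larger than $r$, and let $J=\log(\ell_f/r)$. In the picture of \cite{FL}, vorticity injected at the scale $\ell_f$ needs a time $J/A$ to reach the scale $r$. Meanwhile it accumulates, so that $A^2\gtrsim\eta J/A$, which is the claim. A direct implementation would bound the enstrophy flux, and this requires a third moment of $\omega$.

We therefore replace one factor $\omega$ in the enstrophy by an auxiliary scalar $\theta$. It is transported by the coarse-grained velocity, it is driven by the same noise $W$, and it saturates at a level $\lambda$ of our choice. Because the noise is shared, the correlation between $\omega$ and $\theta$ is produced at a rate comparable to $\eta$, for a time $\lambda^2/\eta$. By the Cauchy--Schwarz inequality the correlation at scales larger than $r$ cannot exceed $\lambda A$. So, if $\lambda$ is a large multiple of $A$, most of it has to flow through all the scales between $\ell_f$ and $r$. Since $\theta$ is bounded, a commutator estimate (Theorem \ref{th:comm}) shows that the \emph{sum} of the fluxes through these scales is $O(\lambda A^2)$. Hence $\eta J\lesssim A^3$.

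\subsubsection*{Applications}
The first application concerns the cumulative enstrophy spectrum of a stationary solution,
\[
Z(K):=\sum_{|k|\le K}\EE|\hat\omega(k)|^2 .
\]

\begin{corollary}\label{cor:spectrum}
\emph{(i)} If $0<\alpha\le\eta^{1/3}$ and $C\eta^{1/3}/\alpha\le K\ell_f\le\ell_f/\ell_\nu$, then
\[
Z(K)\ge c\min\big\{\eta/\alpha,\ \big(\eta\log(K\ell_f)\big)^{2/3}\big\}.
\]
\emph{(ii)} Consider a sequence of stationary solutions with $\eta$ and $\ell_f$ fixed, $\nu\to0$ and $\alpha\to0$, on tori of arbitrary sizes. If there are $D>0$ and $\gamma\ge0$ such that all of them satisfy $Z(K)\le D\,(\log(e+K\ell_f))^\gamma$ for every $K>0$, then $\gamma\ge2/3$.
\end{corollary}

Thus, as long as the enstrophy at scales larger than $\ell_f$ stays bounded, no power law steeper than $k^{-3}$ can hold uniformly in the limit. Moreover, a law $k^{-3}(\log k)^{-\beta}$ requires $\beta\le1/3$.

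The next estimate locates enstrophy at small scales, whether or not there is a condensate.

\begin{theorem}\label{th:vorticity}
Let $\omega$ be a stationary solution, $\Omega:=\EE\norm{\omega}_2^2$ and $\ell_d:=(\nu\Omega/\eta)^{1/2}$. If $\alpha\Omega\le c\eta$, then
\[
V(\rho)\ge c\left(\frac{\eta\log(\rho/\ell_d)}{\Omega}\right)^2
\qquad\text{for every }C\ell_d\le\rho\le\ell_f .
\]
\end{theorem}

If $\Omega\simeq(\eta\log\Rey)^{2/3}$, as Kraichnan predicts, this matches the trivial bound $V\le4\Omega$ whenever $\log(\rho/\ell_d)\simeq\log\Rey$.

We can also quantify how weak the friction must be for any enstrophy to reach the viscous scale.

\begin{theorem}\label{th:friction}
If $\alpha>0$ and $\Rey\ge10^4$, every stationary solution satisfies
\[
\frac{\nu\,\EE\norm{\nabla\omega}_2^2}{\eta}\le C\left(\frac{\eta^{1/3}}{\alpha\,(\log\Rey)^{2/3}}+\frac1{\log\Rey}\right).
\]
\end{theorem}

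So the conclusion of Constantin and Ramos holds, for white noise forcing, even when the friction vanishes, provided that $\alpha\gg\eta^{1/3}(\log\Rey)^{-2/3}$. This is the threshold that Kraichnan's law suggests.

Finally, for forces that are not white in time we obtain the exponent $1/2$ in place of $2/3$.

\begin{theorem}\label{th:general}
Let $W=0$ and let $u$ be a deterministic solution to \eqref{NS} with $\sup_t\norm{u_t}_2<\infty$. Assume that $\norm{g_t}_\infty+\ell^2\norm{\Delta g_t}_2\le H$ for all $t$ and some $\ell,H>0$. Let $r>0$ be such that $r_0:=\max\{r,\nu^{1/2}H^{-1/4}\}\le\ell/100$, and set $J:=\log(\ell/r_0)$. Then
\[
\limsup_{T\to\infty}\frac1T\int_0^T\ip{\omega_t}{g_t}\di t
\ \lesssim\
\left(\alpha+\sqrt{\frac HJ}\,\right)\limsup_{T\to\infty}\frac1T\int_0^T\frac{S(t,r)}{r^2}\di t+\left(\frac HJ\right)^{3/2}.
\]
\end{theorem}

Here $g$ may depend on the solution, so it can include a friction acting only on large scales. If the net injection stays positive and $H$ stays bounded as $\nu,\alpha\to0$, power laws steeper than $k^{-3}$ are again excluded. We do not know whether the exponent $2/3$ holds in this generality.

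\subsection*{Organization of the paper}
Section \ref{sec:comm} contains the commutator estimate. In Section \ref{sec:main} we construct the auxiliary scalar, compute its correlation with the vorticity and prove Theorem \ref{th:main}. The four applications are proved in Section \ref{sec:cons}.

\section{Commutator estimate}\label{sec:comm}

Let $P_s:=e^{s\Delta}$. On periodic functions $P_s$ acts by convolution with the Gaussian kernel of $\R^2$. Hence it is a contraction in every $L^p$ and, uniformly in $L$,
\begin{equation}\label{eq:heat}
\norm{\nabla^jP_sf}_p\lesssim s^{-j/2}\norm{f}_p,\qquad j=1,2,\quad1\le p\le\infty .
\end{equation}
In this section only, we write $f_s:=P_sf$.

Given a smooth divergence free field $v$, a smooth function $\zeta$ and $\theta\in L^\infty$, we set
\begin{equation}\label{eq:Pi}
\Pi(s):=\ip{\zeta}{v\cdot\nabla P_{2s}\theta}+\ip{\theta}{v\cdot\nabla P_{2s}\zeta}.
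\end{equation}
This is the rate of change of $\ip{\zeta_s}{\theta_s}$ when both functions are transported by $v$.

\begin{theorem}\label{th:comm}
For every $s_1>0$,
\[
\int_0^{s_1}|\Pi(s)|\,\frac{\di s}s\lesssim\norm{\theta}_\infty\norm{\nabla v}_2\big(\norm{\zeta}_2^2-\norm{\zeta_{s_1}}_2^2\big)^{1/2}.
\]
\end{theorem}

This is an estimate of Coifman--Meyer type \cite{CM}, and for $\zeta=\theta$ it is a variant of those in \cite{Le,MS}. We give a direct proof, because we need the localized right hand side and a constant independent of $L$. It combines the cancellation of \cite{CET}, in the heat flow form used in \cite{IO}, with the following classical Carleson embedding.

\begin{lemma}\label{lem:carleson}
If $f\in L^2$ and $\norm{\theta}_\infty\le1$, then $\int_0^\infty\norm{f_s\nabla\theta_s}_2^2\di s\le8\norm{f}_2^2$.
\end{lemma}

\begin{proof}
Both $f_s$ and $\theta_s$ solve the heat equation, and $|\theta_s|\le1$. By Young's inequality,
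\begin{align*}
(\Delta-\partial_s)(f_s^2\theta_s^2)
&=2\theta_s^2|\nabla f_s|^2+2f_s^2|\nabla\theta_s|^2+8f_s\theta_s\nabla f_s\cdot\nabla\theta_s\\
&\ge f_s^2|\nabla\theta_s|^2-14|\nabla f_s|^2 .
\end{align*}
Integrate in $x$ and $s$, and use $\norm{f_s\theta_s}_2\le\norm{f}_2$ and $\int_0^\infty\norm{\nabla f_s}_2^2\di s\le\frac12\norm{f}_2^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:comm}]
We may assume that $\norm{\theta}_\infty=1$. Since $v_s$ is divergence free, we have $\ip{v_s\zeta_s}{\nabla\theta_s}+\ip{v_s\theta_s}{\nabla\zeta_s}=0$, and therefore
\[
\Pi(s)=\ip{P_s(v\zeta)-v_s\zeta_s}{\nabla\theta_s}+\ip{P_s(v\theta)-v_s\theta_s}{\nabla\zeta_s}.
\]
Differentiating $\sigma\mapsto P_{s-\sigma}(f_\sigma h_\sigma)$ gives
\[
P_s(fh)-f_sh_s=2\int_0^sP_{s-\sigma}(\nabla f_\sigma\cdot\nabla h_\sigma)\di\sigma .
\]
We apply this identity to each component of $v$ and move $P_{s-\sigma}$ to the other side of the pairing. This yields $|\Pi(s)|\le2I(s)+2I\!I(s)$, where
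\[
I(s):=\int_0^s\ip{|\nabla v_\sigma||\nabla\theta_\sigma|}{|\nabla\zeta_{2s-\sigma}|}\di\sigma,
\qquad
I\!I(s):=\int_0^s\ip{|\nabla v_\sigma||\nabla\theta_{2s-\sigma}|}{|\nabla\zeta_\sigma|}\di\sigma .
\]
Define
\[
\phi(s):=\big\lVert|\nabla v_s||\nabla\theta_s|\big\rVert_2,\qquad
\chi(s):=s^{1/2}\norm{\Delta\nabla v_s}_2,\qquad
z(s):=\mathbf 1_{s\le s_1}\norm{\nabla\zeta_s}_2 .
\]
By Lemma \ref{lem:carleson}, applied to the entries of $\nabla v$, and by Parseval's identity,
\begin{equation}\label{eq:squares}
\int_0^\infty\phi^2\le8\norm{\nabla v}_2^2,\qquad
\int_0^\infty\chi^2=\frac14\norm{\nabla v}_2^2,\qquad
\int_0^\infty z^2=\frac12\big(\norm{\zeta}_2^2-\norm{\zeta_{s_1}}_2^2\big).
\end{equation}
Recall Hardy's inequality: the operator $\mathcal Hf(s):=s^{-1}\int_0^sf$ has norm $2$ on $L^2(0,\infty)$.

Let us estimate $I$. For $\sigma\le s\le s_1$ we have $\norm{\nabla\zeta_{2s-\sigma}}_2\le z(s)$, so
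\[
\int_0^{s_1}I(s)\frac{\di s}s\le\int_0^\infty z\,\mathcal H\phi\le2\norm{z}_{L^2(0,\infty)}\norm{\phi}_{L^2(0,\infty)} .
\]
To estimate $I\!I$, put $t=2s-\sigma\ge\sigma$. We write $\nabla v_\sigma=\nabla v_t-\int_\sigma^t\Delta\nabla v_\rho\di\rho$ and use $\norm{\nabla\theta_t}_\infty\lesssim t^{-1/2}$ to get
\[
\big\lVert|\nabla v_\sigma||\nabla\theta_t|\big\rVert_2\lesssim\phi(t)+t^{-1/2}\int_\sigma^t\chi(\rho)\rho^{-1/2}\di\rho .
\]
For fixed $\sigma$ we have $\di s/s=\di t/(t+\sigma)\le\di t/t$. Since $\int_\rho^\infty t^{-3/2}\di t=2\rho^{-1/2}$, Fubini's theorem gives
\[
\int_0^{s_1}I\!I(s)\frac{\di s}s
\lesssim\int_0^\infty z(\sigma)\int_\sigma^\infty\big(\phi(t)+2\chi(t)\big)\frac{\di t}t\di\sigma
=\int_0^\infty(\phi+2\chi)\,\mathcal Hz .
\]
Hardy's inequality and \eqref{eq:squares} conclude the proof.
\end{proof}

\section{Proof of Theorem \ref{th:main}: lower bound on the structure function}\label{sec:main}

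In this section we fix a solution $u$, with $\norm{g_t}_2$ bounded, and three lengths
\[
0<r\le r_0<r_1,\qquad J:=\log(r_1/r_0)\ge4 .
\]
The solution is coarse-grained at the scale $r$, and fluxes are averaged over the scales between $r_0$ and $r_1$. The core of the proof is the following inequality, in which $a$ and $b$ are the random quantities
\begin{equation}\label{eq:ab}
a^2:=\sum_k\min\{r^{-2},|k|^2\}\,|\hat u(k)|^2,\qquad
b^2:=\norm{P_{r^2}\omega}_2^2-\norm{P_{r_1^2}P_{r^2}\omega}_2^2 .
\end{equation}
By \eqref{eq:fourier}, $\EE a_t^2\simeq S(t,r)/r^2$ and $\EE b_t^2\lesssim V(t,r_1)$.

\begin{proposition}\label{prop:key}
Assume that $g=0$ and $r_1\le\ell_f$. Let $\lambda>0$, and let $A^2$ and $B^2$ be the averages of $\EE a_t^2$ and $\EE b_t^2$ over a time interval of length $\lambda^2/\eta$. Then
\begin{equation}\label{eq:key}
\eta\lesssim\lambda A\left(\frac\eta{\lambda^2}+\alpha+\frac\nu{r_0^2J}\right)+\frac{\lambda A}J\left(B+\frac{r^2}{r_0^2}A\right).
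\end{equation}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{th:main} given Proposition \ref{prop:key}]
Take $r_0=\max\{r,\ell_\nu\}$ and $r_1=\ell_f$. Then $J\ge\log100>4$ and $\nu/r_0^2\le\eta^{1/3}$. Let $K\ge1$ and $0<\eps\le K^{-2}$ be constants to be chosen, and set
\[
A_0^2:=\eps\min\big\{\eta T,\ \eta/\alpha,\ (\eta J)^{2/3}\big\}.
\]
Suppose that $\frac1T\int_0^T\EE a_t^2\di t\le A_0^2$. Choose $\lambda=KA_0$, so that $\tau:=\lambda^2/\eta\le T$. The interval $[0,T]$ contains $\lfloor T/\tau\rfloor\ge T/(2\tau)$ non-overlapping intervals of length $\tau$, and on one of them $A^2\le2A_0^2$. We have $B\le A$ by \eqref{eq:basic} below. Dividing \eqref{eq:key} by $\eta$ we get
\[
1\lesssim\frac1K+K\left(\frac{\alpha A_0^2}\eta+\frac{A_0^2}{\eta^{2/3}J}+\frac{A_0^3}{\eta J}\right)\le\frac1K+3K\eps .
\]
This is false if we fix first $K$ large and then $\eps$ small, both absolute. Hence $\frac1T\int_0^T\EE a_t^2\di t>A_0^2$, which is \eqref{eq:main}. For stationary solutions, let $T\to\infty$.
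\end{proof}

\subsection{The coarse-grained equation}
Set
\[
v:=P_{r^2}u,\qquad\zeta:=P_{r^2}\omega,\qquad R:=P_{r^2}(u\otimes u)-v\otimes v .
\]
The field $v$ is adapted and divergence free, and its paths are continuous with values in $C^m$ for every $m$. By Jensen's inequality the matrix $R$ is nonnegative. Hence $|R|\le\operatorname{tr}R$, and the mean of $\operatorname{tr}R$ is $\sum_k(1-e^{-2r^2|k|^2})|\hat u(k)|^2$. Since also $|k|^2e^{-2r^2|k|^2}\le\min\{r^{-2},|k|^2\}$, we find
\begin{equation}\label{eq:basic}
b\le\norm{\zeta}_2=\norm{\nabla v}_2\le a,\qquad\norm{R}_1\le2r^2a^2 .
\end{equation}
We use $P_{r^2}\psi$ as a test function in \eqref{eq:weak}, together with the identity $\ip{v\otimes v}{\nabla\nabla^\perp\psi}=-\ip{\zeta}{v\cdot\nabla\psi}$. This gives
\begin{equation}\label{eq:zeta}
\begin{split}
\di\ip{\zeta}{\psi}={}&\big(\ip{\zeta}{v\cdot\nabla\psi}-\ip{R}{\nabla\nabla^\perp\psi}+\ip{\zeta}{\nu\Delta\psi-\alpha\psi}+\ip{P_{r^2}g}{\psi}\big)\di t\\
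&+\sum_n\ip{P_{r^2}\sigma_n}{\psi}\di\beta^n .
\end{split}
\end{equation}

Correlations will be measured through the logarithmic average
\[
M:=\frac1{2J}\int_{r_0^2}^{r_1^2}P_{2s}\,\frac{\di s}s .
\]
This is a self-adjoint contraction of $L^2$, whose symbol satisfies $0\le m(k)\le e^{-2r_0^2|k|^2}$. From \eqref{eq:heat} and $1-e^{-x}\le x$ we obtain
\begin{equation}\label{eq:M}
\norm{\nabla^2Mf}_p\lesssim\frac{\norm{f}_p}{r_0^2J},\qquad
1-m(k)\le\frac{r_1^2|k|^2}J,\qquad
1-m(k)e^{-r^2|k|^2}\le\frac{2r_1^2|k|^2}J ,
\end{equation}
where in the last inequality we used $r^2\le r_1^2e^{-2J}\le r_1^2/J$. In particular $\eta_*:=\sum_kq_k\,m(k)e^{-r^2|k|^2}$ satisfies
\begin{equation}\label{eq:etastar}
\eta\,(1-2/J)\le\eta_*\le\eta\qquad\text{if }r_1\le\ell_f .
\end{equation}

\subsection{Test fields and their correlation with the vorticity}

\begin{definition}\label{def:test}
Let $t_0\ge0$ and $\lambda>0$. A \emph{test field} of amplitude $\lambda$ is a progressively measurable process $(\theta_t)_{t\ge t_0}$, with $\theta_{t_0}=0$ and $|\theta|\le\lambda$, such that
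\begin{equation}\label{eq:theta}
\di\ip{\theta}{\psi}=\big(\ip{\theta}{v\cdot\nabla\psi}+\ip{F}{\psi}\big)\di t+\sum_n\ip{\Gamma\sigma_n}{\psi}\di\beta^n
\end{equation}
for every smooth $\psi$. Here $F$ and $\Gamma$ are progressively measurable, $|\Gamma|\le1$, and $\EE\norm{F_t}_2^2$ is locally bounded.
\end{definition}

\begin{lemma}\label{lem:identity}
For every test field, $G(t):=\EE\ip{M\zeta_t}{\theta_t}$ is locally absolutely continuous and
\begin{equation}\label{eq:identity}
G'=\EE\Big[2\eta_*\ip{\Gamma}{1}+\ip{M\zeta}{F-\alpha\theta}+\ip{MP_{r^2}g}{\theta}+\mathcal E\Big],
\end{equation}
where
\begin{equation}\label{eq:error}
|\mathcal E|\lesssim\frac\nu{r_0^2J}\,a\norm{\theta}_2+\frac{\lambda a}J\left(b+\frac{r^2}{r_0^2}a\right).
\end{equation}
\end{lemma}

\begin{proof}
Let $(e_j)$ be the real orthonormal Fourier basis, with $Me_j=m_je_j$. Then $\ip{M\zeta}{\theta}=\sum_jm_j\ip{\zeta}{e_j}\ip{\theta}{e_j}$. We apply It\^o's product rule to each term, using \eqref{eq:zeta} and \eqref{eq:theta}. The stochastic integrals are martingales, because $\theta$ is bounded and $\EE\norm{\zeta_t}_2^2$ is locally bounded. The drifts are bounded by $1+\norm{u}_2^2+\norm{F}_2^2$ times a polynomial in the frequency, while $m_j$ has Gaussian decay. We may therefore take expectations and sum over $j$.

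The quadratic covariation contributes $\sum_n\ip{MP_{r^2}\sigma_n}{\Gamma\sigma_n}$. Applying $MP_{r^2}$ to \eqref{eq:noise} in the variable $x$ and setting $y=x$, we see that $\sum_n\sigma_nMP_{r^2}\sigma_n\equiv2\eta_*$. So this contribution is $2\eta_*\ip{\Gamma}{1}$, and \eqref{eq:identity} holds with
\[
\mathcal E=\nu\ip{\Delta M\zeta}{\theta}-\ip{R}{\nabla\nabla^\perp M\theta}+\ip{\zeta}{v\cdot\nabla M\theta}+\ip{\theta}{v\cdot\nabla M\zeta}.
\]
By \eqref{eq:basic} and \eqref{eq:M}, the first two terms are bounded by $C\nu a\norm{\theta}_2/(r_0^2J)$ and $C\lambda a^2r^2/(r_0^2J)$. The sum of the last two is $\frac1{2J}\int_{r_0^2}^{r_1^2}\Pi(s)\frac{\di s}s$, with $\Pi$ as in \eqref{eq:Pi}. Theorem \ref{th:comm}, with $s_1=r_1^2$, bounds it by $C\lambda ab/J$.
\end{proof}

We construct test fields along the flow $X_t$ of $v$, with $X_{t_0}=\mathrm{id}$. This is an adapted family of volume preserving diffeomorphisms. Given $\kappa\ge0$, define $\Theta$ by
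\begin{equation}\label{eq:Theta}
\Theta_t(X_t(y)):=\sum_n\int_{t_0}^te^{-\kappa(t-s)}\sigma_n(X_s(y))\di\beta^n_s ,
\end{equation}
choosing a jointly measurable version of the stochastic integral.

\begin{lemma}\label{lem:test}
For every $y$, the variable $\Theta_t(X_t(y))$ is a centered Gaussian with variance $2\eta\int_0^{t-t_0}e^{-2\kappa s}\di s$. For every $\lambda>0$, the process $\theta:=\lambda\sin(\Theta/\lambda)$ is a test field of amplitude $\lambda$, with
\[
\Gamma=\cos(\Theta/\lambda),\qquad F=-\kappa\,\Theta\cos(\Theta/\lambda)-\frac\eta{\lambda^2}\,\theta .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:noise}, $\sum_n\sigma_n^2\equiv2\eta$. Hence the martingale $N_t(y):=\sum_n\int_{t_0}^t\sigma_n(X_s(y))\di\beta^n_s$ has quadratic variation $2\eta(t-t_0)$, and it is a Brownian motion by L\'evy's theorem. The process $Y_t:=\Theta_t(X_t(y))$ solves $\di Y=-\kappa Y\di t+\di N$, which gives the first claim.

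By It\^o's formula, $h:=\lambda\sin(Y/\lambda)$ satisfies
\[
\di h=\cos(Y/\lambda)\di N-\big(\kappa Y\cos(Y/\lambda)+\eta\lambda^{-2}h\big)\di t .
\]
Moreover $\di\,[h\,\psi(X)]=\psi(X)\di h+h\,(v\cdot\nabla\psi)(X)\di t$. We average in $y$, using the stochastic Fubini theorem, and change variables through $X_t$. This yields \eqref{eq:theta}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:key}}
Let $\tau=\lambda^2/\eta$ and let $[t_0,t_0+\tau]$ be the given interval. We use the test field of Lemma \ref{lem:test} with $\kappa=0$. Then $F=-\theta/\tau$. Since $X_t$ preserves volume and $\Theta_t(X_t(y))$ is Gaussian with variance $2\eta(t-t_0)$,
\[
\EE\ip{\Gamma_t}{1}=e^{-(t-t_0)/\tau}.
\]
By \eqref{eq:etastar} we have $2\eta_*\ge\eta$, and by \eqref{eq:basic} we have $|\ip{M\zeta}{\theta}|\le\lambda a$. Lemma \ref{lem:identity} therefore gives
\[
\eta\,e^{-(t-t_0)/\tau}\le G'(t)+\lambda\left(\frac1\tau+\alpha\right)\EE a_t+\EE|\mathcal E_t| .
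\]
Multiply by $w(t):=1-(t-t_0)/\tau\in[0,1]$ and average over the interval. The left hand side becomes $\eta/e$. Since $G(t_0)=0$ and $w(t_0+\tau)=0$, an integration by parts gives
\[
\frac1\tau\int_{t_0}^{t_0+\tau}wG'\di t=\frac1{\tau^2}\int_{t_0}^{t_0+\tau}G\di t\le\frac{\lambda A}\tau .
\]
The remaining terms are bounded by \eqref{eq:error} and the Cauchy--Schwarz inequality, and \eqref{eq:key} follows. \qed

\begin{remark}\label{rk:sharp}
The exponent $2/3$ cannot be improved by an argument that uses only the transport of $\omega$ and the relation $\EE\norm{\nabla u}_2^2\simeq\EE\norm{\omega}_2^2$. For the random flows $U$ of \cite{BBPS}, a stationary passive scalar with a fixed white source and small diffusivity $\kappa$ has variance comparable to $\log(1/\kappa)$. Take the velocity $AU(At,x)$, the diffusivity $\nu$ and the injection rate $\eta$. After rescaling time, the variance becomes comparable to $(\eta/A)\log(A/\nu)$. For $A^3=\eta\log(1/\nu)$ and $\nu\to0$, both this variance and the mean square velocity gradient are of order $(\eta\log(1/\nu))^{2/3}$. This pair is, of course, not a solution to \eqref{NS}.
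\end{remark}

\section{Consequences for the enstrophy cascade}\label{sec:cons}

\subsection{Proof of Corollary \ref{cor:spectrum}: the cumulative spectrum}
For (i), take $r=(\ell_f/K)^{1/2}$. If $C\ge10^4$, then $\ell_\nu\le1/K\le r\le\ell_f/100$. Moreover $\log(\ell_f/r)=\frac12\log(K\ell_f)$ and $(rK)^2=K\ell_f$. By Theorem \ref{th:main}, \eqref{eq:fourier} and \eqref{eq:balance},
\[
\min\big\{\eta/\alpha,\ (\eta\log(K\ell_f))^{2/3}\big\}
\lesssim Z(K)+\frac{\EE\norm{\omega}_2^2}{(rK)^2}
\le Z(K)+\frac\eta{\alpha K\ell_f}
\le Z(K)+\frac{\eta^{2/3}}C .
\]
The left hand side is at least $\eta^{2/3}$, so the last term can be absorbed when $C$ is large.

For (ii), fix $r\le\ell_f/100$. By Fubini's theorem,
\[
\sum_k\min\{1,(r|k|)^{-2}\}\,\EE|\hat\omega(k)|^2=2\int_1^\infty Z(\rho/r)\frac{\di\rho}{\rho^3}\le C_\gamma D\big(\log(\ell_f/r)\big)^\gamma .
\]
Far enough along the sequence, Theorem \ref{th:main} bounds the left hand side from below by $c(\eta\log(\ell_f/r))^{2/3}$. Letting $r\to0$ we conclude that $\gamma\ge2/3$. \qed

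\subsection{Proof of Theorem \ref{th:vorticity}: vorticity increments}
We apply Proposition \ref{prop:key} with $r_0=\ell_d$, $r_1=\rho$ and $\lambda=K\Omega^{1/2}$. For every $r\le r_0$ we have $A^2\le\Omega$ and $B^2\lesssim V(\rho)$. Letting $r\to0$ in \eqref{eq:key} and using $\nu\Omega/r_0^2=\eta$, we obtain
\[
\eta\lesssim\frac\eta K+K\alpha\Omega+\frac{K\eta}J+\frac{K\Omega\,V(\rho)^{1/2}}J,\qquad J=\log(\rho/\ell_d).
\]
Fix $K$ so large that the first term can be absorbed. The second and third terms can then be absorbed as well, provided that $\alpha\Omega/\eta$ is small and $J$ is large. What remains is the claim. \qed

\subsection{Proof of Theorem \ref{th:friction}: vanishing friction}
Take $r=r_0=\ell_\nu$ and $r_1=\ell_f$, so that $J=\frac12\log\Rey$. Set
\[
\mu^2:=\frac\eta\alpha,\qquad\lambda:=(\eta J)^{1/3},\qquad\eps:=\frac{\mu^2}{\lambda^2}=\frac{\eta^{1/3}}{\alpha J^{2/3}} .
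\]
By \eqref{eq:balance}, $\EE a^2\le\EE\norm{\omega}_2^2\le\mu^2$. We use the test field of Lemma \ref{lem:test} with $t_0=0$ and $\kappa=\alpha$. The Gaussian variables $\Theta_t(X_t(y))$ now have variance at most $\mu^2$. Hence
\[
\EE\norm{\theta}_2^2\le\mu^2,\qquad\EE\norm{\Theta}_6^6\le15\mu^6,\qquad\EE\ip{\Gamma}{1}\ge1-\eps/2 .
\]
Write $F=-\alpha\theta+\tilde F$. Since $|\sin x-x\cos x|\le|x|^3/3$, we have $|\tilde F|\le\lambda^{-2}(\alpha|\Theta|^3+\eta|\Theta|)$. Consequently
\[
\EE|\ip{M\zeta}{\tilde F}|\lesssim\mu\,\lambda^{-2}(\alpha\mu^3+\eta\mu)=2\eta\eps .
\]
By \eqref{eq:error} and $\nu/r_0^2=\eta^{1/3}$,
\[
\EE|\mathcal E|\lesssim\frac{\eta^{1/3}\mu^2}J+\frac{\lambda\mu^2}J\le2\eta\eps .
\]
Lemma \ref{lem:identity} and \eqref{eq:etastar} now give $G'+2\alpha G\ge2\eta\,(1-C\eps-2/J)$, and so
\[
\liminf_{t\to\infty}G(t)\ge\mu^2(1-C\eps-2/J).
\]
On the other hand $G\le\frac12\EE\norm{\omega}_2^2+\frac12\mu^2$. It follows that $\alpha\,\EE\norm{\omega}_2^2\ge\eta\,(1-2C\eps-4/J)$, and the enstrophy balance \eqref{eq:balance} finishes the proof. \qed

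\subsection{Proof of Theorem \ref{th:general}: general forces}
Take $r_1=\ell$ and set
\[
\gamma:=\sqrt{H/J},\qquad\tau:=(\alpha+\gamma)^{-1},\qquad
\theta_t(X_t(y)):=\int_0^te^{-(t-s)/\tau}g_s(X_s(y))\di s .
\]
Then $\theta$ is a test field of amplitude $\lambda=H\tau$, with $t_0=0$, $\Gamma=0$ and $F=g-\theta/\tau$. Since $X_t$ preserves volume,
\begin{equation}\label{eq:thetaenergy}
\frac{\di}{\di t}\frac12\norm{\theta}_2^2=\ip{g}{\theta}-\frac1\tau\norm{\theta}_2^2 .
\end{equation}

We first remove the smoothing from the terms that contain $g$. By \eqref{eq:M},
\[
\norm{g-Mg}_2\le\gamma^2,\qquad\norm{g-MP_{r^2}g}_2\le2\gamma^2 .
\]
The elementary bound $|k|(1-e^{-r^2|k|^2})\le r^2|k|^2\min\{r^{-1},|k|\}$ gives
\[
|\ip{\omega}{g-P_{r^2}g}|\le a\,r^2\norm{\Delta g}_2\le a\gamma^2 .
\]
Hence $|\ip{M\zeta}{g}-\ip{\omega}{g}|\le2a\gamma^2$.

Next, $\nu/(r_0^2J)\le\gamma\le1/\tau$ and $\lambda/J=\gamma^2\tau\le1/\tau$. Thus \eqref{eq:error} gives $|\mathcal E|\lesssim(a\norm{\theta}_2+a^2)/\tau$. Subtracting \eqref{eq:thetaenergy} from \eqref{eq:identity} and using $\alpha\le1/\tau$, we get
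\begin{align*}
\frac{\di}{\di t}\Big(G-\frac12\norm{\theta}_2^2\Big)
&\ge\ip{\omega}{g}-2a\gamma^2+\frac{\norm{\theta}_2^2}\tau-C\Big(\frac a\tau+\gamma^2\Big)\norm{\theta}_2-\frac{Ca^2}\tau\\
&\ge\ip{\omega}{g}-C\Big(\frac{a^2}\tau+\gamma^3\Big).
\end{align*}
In the last step we used Young's inequality and $\tau\gamma\le1$. The function $G-\frac12\norm{\theta}_2^2$ is bounded in time, because $\norm{\zeta}_2\le\norm{u}_2/r$. Averaging over $[0,T]$, letting $T\to\infty$ and recalling that $a_t^2\simeq S(t,r)/r^2$, we obtain the theorem. \qed

\begin{thebibliography}{99}

\bibitem{Ba} G.~K. Batchelor, \emph{Computation of the energy spectrum in homogeneous two-dimensional turbulence}, Phys. Fluids 12 (1969), II-233--II-239.

\bibitem{BBPS} J. Bedrossian, A. Blumenthal, S. Punshon-Smith, \emph{The Batchelor spectrum of passive scalar turbulence in stochastic fluid mechanics at fixed Reynolds number}, Comm. Pure Appl. Math. 75 (2022), 1237--1291.

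\bibitem{BCPW} J. Bedrossian, M. Coti Zelati, S. Punshon-Smith, F. Weber, \emph{Sufficient conditions for dual cascade flux laws in the stochastic 2d Navier--Stokes equations}, Arch. Ration. Mech. Anal. 237 (2020), 103--145.

\bibitem{BE} G. Boffetta, R.~E. Ecke, \emph{Two-dimensional turbulence}, Annu. Rev. Fluid Mech. 44 (2012), 427--451.

\bibitem{BN} E. Bru\`e, Q.-H. Nguyen, \emph{Advection diffusion equations with Sobolev velocity field}, Comm. Math. Phys. 383 (2021), 465--487.

\bibitem{CM} R.~R. Coifman, Y. Meyer, \emph{Au del\`a des op\'erateurs pseudo-diff\'erentiels}, Ast\'erisque 57 (1978).

\bibitem{CET} P. Constantin, W. E, E.~S. Titi, \emph{Onsager's conjecture on the energy conservation for solutions of Euler's equation}, Comm. Math. Phys. 165 (1994), 207--209.

\bibitem{CR} P. Constantin, F. Ramos, \emph{Inviscid limit for damped and driven incompressible Navier--Stokes equations in $\R^2$}, Comm. Math. Phys. 275 (2007), 529--551.

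\bibitem{CoR} W. Cooperman, K. Rowan, \emph{Fourier mass lower bounds for Batchelor-regime passive scalars}, preprint (2025).

\bibitem{CDL} G. Crippa, C. De Lellis, \emph{Estimates and regularity results for the DiPerna--Lions flow}, J. Reine Angew. Math. 616 (2008), 15--46.

\bibitem{Ey96} G.~L. Eyink, \emph{Exact results on stationary turbulence in 2D: consequences of vorticity conservation}, Phys. D 91 (1996), 97--142.

\bibitem{Ey01} G.~L. Eyink, \emph{Dissipation in turbulent solutions of 2D Euler equations}, Nonlinearity 14 (2001), 787--802.

\bibitem{FL} G. Falkovich, V. Lebedev, \emph{Universal direct cascade in two-dimensional turbulence}, Phys. Rev. E 50 (1994), 3883--3899.

\bibitem{IO} P. Isett, S.-J. Oh, \emph{A heat flow approach to Onsager's conjecture for the Euler equations on manifolds}, Trans. Amer. Math. Soc. 368 (2016), 6519--6537.

\bibitem{Kr67} R.~H. Kraichnan, \emph{Inertial ranges in two-dimensional turbulence}, Phys. Fluids 10 (1967), 1417--1423.

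\bibitem{Kr71} R.~H. Kraichnan, \emph{Inertial-range transfer in two- and three-dimensional turbulence}, J. Fluid Mech. 47 (1971), 525--535.

\bibitem{KS} S. Kuksin, A. Shirikyan, \emph{Mathematics of two-dimensional turbulence}, Cambridge University Press, 2012.

\bibitem{Le} F. L\'eger, \emph{A new approach to bounds on mixing}, Math. Models Methods Appl. Sci. 28 (2018), 829--849.

\bibitem{MS} D. Meyer, C. Seis, \emph{Propagation of regularity for transport equations: a Littlewood--Paley approach}, Indiana Univ. Math. J. 73 (2024), 445--473.

\bibitem{Mo} H.~K. Moffatt, \emph{Geophysical and astrophysical turbulence}, in: Advances in Turbulence, Springer, 1987.

\bibitem{Po} A.~M. Polyakov, \emph{The theory of turbulence in two dimensions}, Nuclear Phys. B 396 (1993), 367--385.

\bibitem{Sa} P.~G. Saffman, \emph{On the spectrum and decay of random two-dimensional vorticity distributions at large Reynolds number}, Stud. Appl. Math. 50 (1971), 377--383.

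\bibitem{SF} P.-L. Sulem, U. Frisch, \emph{Bounds on energy flux for finite energy turbulence}, J. Fluid Mech. 72 (1975), 417--423.

\bibitem{TD} C.~V. Tran, D.~G. Dritschel, \emph{Vanishing enstrophy dissipation in two-dimensional Navier--Stokes turbulence in the inviscid limit}, J. Fluid Mech. 559 (2006), 107--116.

\end{thebibliography}

\end{document}
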